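\documentclass{article}

\usepackage[english]{babel}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemm}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\W}{\mathcal{W}}

\title{The Faber-Krahn inequality for the Lam\'e system and for thick Reissner-Mindlin plates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent
{\bf Abstract:} We study whether the ball minimizes the first Dirichlet eigenvalue of the Lam\'e system among open sets of given measure in $\R^N$. We prove that it does if and only if $N=2$ and the Poisson ratio is at least a threshold $\nu_*$, where $0.408<\nu_*<0.4984$. Above the threshold the disk is the only minimizer. This confirms a prediction of Henrot, Lemenant and Privat, with no assumption on the regularity or the topology of the competitors. We also obtain the Faber-Krahn inequality for the Stokes operator on arbitrary planar open sets. Finally, we show that the same threshold governs the Rayleigh conjecture for thick Reissner-Mindlin plates with a large correction factor.

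\section{Introduction}

Let $N\ge2$, let $\Omega\subset\R^N$ be a non-empty open set of finite measure, and let $\lambda,\mu$ be constants with $\mu>0$ and $\lambda+\mu>0$. The free vibrations of an isotropic elastic body held fixed along its boundary are governed by the Lam\'e system
\begin{equation}\label{lame}
\left\{\begin{array}{ll}
-\mu\Delta u-(\lambda+\mu)\nabla\dv u=\mu\Lambda u,&\text{in }\Omega,\\
u=0,&\text{on }\partial\Omega .
\end{array}\right.
\end{equation}
The eigenvalues $\Lambda$ depend on the material only through
$$a=\frac{\lambda+\mu}{\mu}=\frac1{1-2\nu}>0,$$
where $\nu<1/2$ is the Poisson ratio. We denote the first one by $\Lambda_a[\Omega]$, and we ask whether the ball minimizes it at fixed measure. Throughout, $j_p$ is the first positive zero of the Bessel function $J_p$.

For the membrane the answer is the Faber-Krahn inequality. For the clamped plate it is the Rayleigh conjecture, see Nadirashvili~\cite{nad}, Ashbaugh and Benguria~\cite{ab} and Suragan~\cite{sur}. Much less is known for the systems of elasticity. Buoso and Lamberti~\cite{bl} proposed the analogous conjecture for the Reissner-Mindlin system, which couples the Lam\'e operator with a scalar equation. They supported it by showing that balls are critical for the symmetric functions of the eigenvalues.

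For problem (\ref{lame}), Henrot, Lemenant and Privat~\cite{hlp} proved that optimal sets exist. In the plane they showed that the disk is a local minimizer for $\nu>0.349\ldots$, and that it is not a global minimizer for $\nu\le0.4$. They gave heuristic reasons to expect global minimality for $\nu$ close to $1/2$. As far as we know, global minimality has not been established for any value of $\nu$. The limit $\nu\to1/2$ is the Stokes problem. There the disk is a local minimizer and is conjectured to be a global one, whereas the ball in $\R^3$ is not optimal, see Henrot, Mazari-Fouquer and Privat~\cite{hmp}.

Our main result is Theorem~\ref{main}. It states that there is a constant $a_*$, with $5.44<a_*\le300$, such that
\begin{equation}\label{intromain}
\text{balls minimize }\Lambda_a\text{ at fixed measure}\quad\Longleftrightarrow\quad N=2\ \text{ and }\ a\ge a_* .
\end{equation}
In that range $|\Omega|\,\Lambda_a[\Omega]\ge\pi j_1^2$, and for $a>a_*$ equality holds only for disks, up to sets of zero capacity. The exact value of $a_*$ remains open. The proof treats separately the solenoidal and the potential part of the displacement $u$.

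In Section~3 we prove the sharp planar inequality
\begin{equation}\label{introleray}
\int_\Omega|\nabla u|^2dx\ge\frac{\pi j_1^2}{|\Omega|}\int_\Omega|\mathbb Pu|^2dx,\qquad u\in H^1_0(\Omega)^2,
\end{equation}
where $\mathbb P$ is the Leray projection onto solenoidal fields. See Theorem~\ref{leray}. If $\dv u=0$ and $\Omega$ is simply connected, this is the P\'olya-Szeg\H o inequality for the buckling load, recently obtained by Tang and Zhang~\cite{tz}; see Dai, Sun and Zhang~\cite{dsz} for a proof in dimensions $2$ to $47$. We use their calibration, as presented in \cite{dsz}. It consists of a homogeneous function of the pair $(w,\nabla w)$ and of two divergence terms. The new point is that it still works when $\nabla w$ is replaced by an independent vector field, at a quadratic cost, and when $w$ takes arbitrary constant values on the holes of $\Omega$. In particular, the planar Stokes conjecture follows for every topology, see Corollary~\ref{stokes}.

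In Section~4 we estimate $u-\mathbb Pu$ by $\dv u$. This needs a different idea. The method of \cite{tz,dsz} bounds the ratio between the eigenvalue and the membrane eigenvalue of the same set, and for the Lam\'e system this ratio is never minimized by the disk, since its infimum is $1$ by \cite{hlp}. The estimate we need is a Poincar\'e-Wirtinger inequality, and it fails on sets with thin necks. We show that on a suitable subset of $\Omega$, which is at least as good a competitor, it holds with a constant of order $\sqrt a$. Since the energy penalizes the divergence with weight $a$, this is enough when $a$ is large.

In Section~5 we exclude the ball in all the remaining cases and prove (\ref{intromain}). We then return to the conjecture of \cite{bl}. For thick plates with correction factor $k>(j_{N/2}/j_{N/2-1})^2$, it is true if $N=2$ and $a>a_*$, and false if $N\ge3$ or $a<a_*$. See Theorem~\ref{rm}. Hence it cannot hold for all the parameters allowed in \cite{bl}. This range of $k$ does not include the engineering value $5/6$.

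\section{Preliminaries and Notation}

This section fixes the variational setting and introduces the stream functions which we use on multiply connected sets.

\subsection{The Lam\'e eigenvalue problem}

Functions in $H^1_0(\Omega)$ are extended by zero, and $\|\cdot\|$ is the norm of $L^2(\R^N)$. We set
$$
Q_a(u)=\|\nabla u\|^2+a\|\dv u\|^2,\qquad
\Lambda_a[\Omega]=\min_{u\in H^1_0(\Omega)^N\setminus\{0\}}\frac{Q_a(u)}{\|u\|^2}.
$$
The minimum exists because $H_0^1(\Omega)$ is compactly embedded in $L^2$ when $|\Omega|<\infty$. The quantity $|\Omega|^{2/N}\Lambda_a[\Omega]$ is invariant under dilations, and it is non-decreasing and concave in $a$.

Let $B$ be the unit ball. The first two distinct eigenvalues of the Dirichlet Laplacian on $B$ are $j_{N/2-1}^2$ and $j_{N/2}^2$. The field
\begin{equation}\label{rot}
u_*(x)=|x|^{-N/2}J_{N/2}(j_{N/2}|x|)\,(-x_2,x_1,0,\dots,0)
\end{equation}
vanishes on $\partial B$ and satisfies $\dv u_*=0$ and $-\Delta u_*=j_{N/2}^2u_*$. Therefore
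\begin{equation}\label{upper}
\Lambda_a[B]\le j_{N/2}^2\qquad\text{for all }a>0 .
\end{equation}

\subsection{Stream functions}

For $p,q\in\R^2$ we write $p^\perp=(-p_2,p_1)$ and $p\times q=p_1q_2-p_2q_1$. Given a measurable set $\Omega\subset\R^2$ with $0<|\Omega|<\infty$, let
$$\W(\Omega)=\{w\in H^1(\R^2):\ \nabla w=0\text{ a.e. in }\R^2\setminus\Omega\}.$$
If $\nabla w\in L^1(\R^2)^2$, then $\|w-c\|\le C\|\nabla w\|_{L^1}$ for some $c\in\R$, with $C$ universal, see \cite[Thm.~3.47]{afp}. Consequently $\W(\Omega)$ is complete for the norm $\|\nabla w\|$. Moreover, every $z\in L^2(\R^2)^2$ which is divergence free in $\R^2$ and vanishes a.e. outside $\Omega$ has the form $z=\nabla^\perp w$ with $w\in\W(\Omega)$.

The elements of $\W(\Omega)$ need not vanish outside $\Omega$, but the classical symmetrization argument still applies to them.

\begin{lemm}\label{fk}
Let $|\Omega|=\pi$ and $v\in\W(\Omega)$. Then $\|\nabla v\|^2\ge j_0^2\int_\Omega v^2dx$. If equality holds and $v\neq0$, then $\Omega$ is a disk up to a null set.
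\end{lemm}

{\bf Proof.} We may assume that $v\ge0$. For $0<s\le\pi$ let
$$f(s)=\inf\{h\ge0:\ |\Omega\cap\{v>h\}|\le s\},\qquad m(s)=\int_{\{v>f(s)\}}|\nabla v|^2dx .$$
Let $p(h)$ be the perimeter of $\{v>h\}$ in $\R^2$. If $s_1<s_2$, the set $\Omega\cap\{f(s_2)<v<f(s_1)\}$ has measure at most $s_2-s_1$. Since $\nabla v=0$ outside $\Omega$, the isoperimetric inequality, the coarea formula and the Cauchy-Schwarz inequality give
\begin{equation}\label{coarea}
2\sqrt{\pi s_1}\,\big(f(s_1)-f(s_2)\big)\le\int_{f(s_2)}^{f(s_1)}p\,dh\le\sqrt{(s_2-s_1)(m(s_2)-m(s_1))}.
\end{equation}
Thus $f$ is locally absolutely continuous on $]0,\pi]$, $f(\pi)=0$, and $4\pi sf'^2\le m'$ a.e. It follows that $v^*(x)=f(\pi|x|^2)$ belongs to $H^1_0(B)$, with $\|\nabla v^*\|\le\|\nabla v\|$ and $\|v^*\|^2=\int_\Omega v^2dx$. This proves the inequality.

In the case of equality, $v^*$ is a positive multiple of $J_0(j_0|x|)$ and $4\pi sf'^2=m'$ a.e. The second inequality in (\ref{coarea}) then yields $p(h)^2\le4\pi|\Omega\cap\{v>h\}|$ for a.e. $h\in\,]0,f(0^+)[$. For these $h$, the set $\{v>h\}$ is a disk contained in $\Omega$, up to null sets. These disks are nested and their areas tend to $\pi$ as $h\to0$. \hfill$\Box$

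\section{The solenoidal part}

\subsection{Radial profiles}

For $0\le r\le1$ we set
$$
R(r)=-\frac{2J_1(j_1r)}{j_1J_0(j_1)},\qquad W(r)=\int_r^1R,\qquad V(r)=\frac{2J_0(j_0r)}{j_0J_1(j_0)} .
$$
These functions are positive on $]0,1[$ and vanish at $r=1$. Moreover $R'(1)=V'(1)=-2$ and
$$R''+R'/r-R/r^2+j_1^2R=0,\qquad V''+V'/r+j_0^2V=0 .$$
We also define
\begin{equation}\label{HG}
H=r\big(V'^2+j_0^2V^2-R'^2-j_1^2R^2\big)+\frac{R^2}r,\qquad G=r(H+VV'-RR').
\end{equation}
Differentiating and using the two equations, we find
\begin{equation}\label{HGder}
H'=R'^2-\frac{R^2}{r^2}-j_1^2R^2-V'^2+j_0^2V^2,\qquad G'=H-\frac{2R^2}r,
\end{equation}
and then
\begin{equation}\label{Gsecond}
\Big(\frac{G'}r\Big)'=\frac2r\Big(\big(R'-R/r\big)^2-V'^2\Big).
\end{equation}
Note that $G(0)=G(1)=G'(1)=0$.

\begin{lemm}\label{pos}
For every $0<r<1$ the quadratic form
$$
\mathcal B_r(x,y)=(Rx+R'y)^2+j_1^2(Wx+W'y)^2-(Vx+V'y)^2-\frac{(Gx+G'y/2)^2}{R^2}
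$$
is positive definite on $\R^2$. Moreover, $G$ and $H$ are $O((1-r)^3)$ as $r\to1$.
\end{lemm}

{\bf Proof.} \emph{Step 1: power series.} As in \cite{sur}, we expand in $\tau=1-r^2$. We write $s=1-\tau$ and denote $d/d\tau$ by a dot. Put
$$V=A(\tau),\qquad R=\sqrt s\,P(\tau),\qquad U=\int_0^\tau P=2W,$$
and $X=j_1^2/4=3.670492\ldots$, $Y=j_0^2/4=1.445796\ldots$ Then
\begin{equation}\label{ode}
s\ddot A-\dot A+YA=0,\qquad s\ddot P-2\dot P+XP=0 .
\end{equation}
The Taylor coefficients at $\tau=0$ are given by $A_0=P_0=0$, $A_1=P_1=1$ and
$$
A_{n+1}=\frac{n^2A_n-YA_{n-1}}{n(n+1)},\qquad P_{n+1}=P_n-\frac{XP_{n-1}}{n(n+1)} .
$$
The functions $A,\dot A,P,\dot P$ are multiples of $J_0(j_0\sqrt s)$, $J_1(j_0\sqrt s)/\sqrt s$, $J_1(j_1\sqrt s)/\sqrt s$ and $J_2(j_1\sqrt s)/s$. They are entire in $\tau$ of order $1/2$, and their zeros are real and non-positive. Hence any product of them has the form $\tau^m\prod_i(1+\epsilon_i\tau)$ with $\epsilon_i>0$.

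By Newton's inequalities, the coefficients $c_n$, $n\ge m$, of such a product are positive and $c_{n+1}/c_n$ is non-increasing. In particular $\sum_{n\ge6}c_n\le c_5c_6/(c_5-c_6)$. The recurrences give the following values, rounded to four decimals. The last column is an upper bound for $\sum_{n\ge6}c_n$.
{\small$$
\begin{array}{c|ccccccc|c}
&c_0&c_1&c_2&c_3&c_4&c_5&c_6&\text{tail}\\\hline
A&0&1&0.5&0.0924&0.0090&0.0005&0.0000&0.0001\\
P&0&1&1&0.3883&0.0824&0.0111&0.0010&0.002\\
P^2&0&0&1&2&1.7765&0.9413&0.3377&0.53\\
2A\dot A&0&2&3&1.7389&0.5522&0.1120&0.0159&0.02\\
P\dot P&0&1&3&3.5530&2.3531&1.0132&0.3091&0.45\\
\dot A^2&1&2&1.5542&0.6265&0.1546&0.0258&0.0031&0.004\\
\dot P^2&1&4&6.3295&5.3180&2.7859&1.0026&0.2642&0.36
\end{array}
$$}

From now on $0<\tau<1$. After rescaling $y$, we may replace primes by dots in $\mathcal B_r$. We then replace $(x,y)$ by $(x/\tau^2,y/\tau)$.

\emph{Step 2: the first three terms.} Their sum becomes $\delta x^2+d\,xy+\sigma y^2$, where $\delta=D/\tau^4$, $d=\dot D/\tau^3$, $\sigma=E/\tau^2$ and
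$$
D=sP^2+XU^2-A^2,\qquad E=s\dot P^2+XP^2-P\dot P-\dot A^2+\frac{P^2}{4s}.
$$
By (\ref{ode}) we have $XU=1+P-s\dot P$ and $s\dot P^2+XP^2=1+3\int_0^\tau\dot P^2$. The first identity gives $\dot D=P^2+2P-2A\dot A$, so the table yields
$$1.03+1.38\tau+0.85\tau^2\le d\le1.04+1.39\tau+1.4\tau^2 .$$
Integrating the lower bound for $\dot D$, we get
\begin{equation}\label{b1}
7(\delta-1/4)\ge0.05+1.93\tau+0.99\tau^2\ge d-1>0 .
\end{equation}
The second identity and the table give $E-P^2/(4s)\ge\tau^2(1.44+2.14\tau+1.48\tau^2)$. Since $P\ge\tau+\tau^2$, we also have $P^2/(s\tau^2)\ge1/s+2\tau+3\tau^2$. Hence
\begin{equation}\label{b2}
\sigma-1-\frac1{4s}\ge0.44+2.64\tau+2.23\tau^2\ge\frac74(d-1).
\end{equation}
By (\ref{b1}) and (\ref{b2}), $4(\delta-\frac14)(\sigma-1-\frac1{4s})\ge(d-1)^2$. Therefore
\begin{equation}\label{b3}
\delta x^2+d\,xy+\sigma y^2\ge q(x,y):=\frac{(x+2y)^2}4+\frac{y^2}{4s}.
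\end{equation}

\emph{Step 3: the last term.} Identity (\ref{Gsecond}) reads $\ddot G=2(s\dot P^2-\dot A^2)$. The coefficients of $\dot P^2$ decrease from $c_2$ on, because $c_3<c_2$. Thus all the coefficients of $\ddot G$ of order at least three are negative, and
$$g:=G/\tau^3=\tfrac13+g_1\tau-\sum_{n\ge2}g_n\tau^n,\qquad g_n>0 .$$
In particular $G$ and $H=2r(P^2-\dot G)$ are $O(\tau^3)$.

Since $g(1)=0$, both $g/s$ and $g-\tau\dot g$ have non-negative Taylor coefficients. Both equal $1/3$ at $\tau=0$. By (\ref{HG}) and (\ref{HGder}), their common value at $\tau=1$ is
$$-\dot g(1)=2YA(1)^2-P(1)^2<2Y\cdot1.604^2-2.48^2<4/3 .$$
By convexity, both lie between $0$ and $1/3+\tau$. As $4s(1/3+\tau)\le16/9$, we obtain
$$
\frac{4g^2}s+(g-\tau\dot g)^2\le\frac{16}9\Big(\frac13+\tau\Big)+\Big(\frac13+\tau\Big)^2<1+2\tau+1.7\tau^2\le\frac{P^2}{\tau^2}.
$$
By the Cauchy-Schwarz inequality, the last term subtracted in $\mathcal B_r$ satisfies
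$$
\frac{\tau^2}{sP^2}\Big(g(x+2y)-\frac{g-\tau\dot g}2\,y\Big)^2\le\frac{\tau^2}{P^2}\Big(\frac{4g^2}s+(g-\tau\dot g)^2\Big)q(x,y)<q(x,y)
$$
for $(x,y)\ne0$. Together with (\ref{b3}), this proves the lemma. \hfill$\Box$

\subsection{The calibration}

The next theorem gives (\ref{introleray}) when $z=\mathbb Pu$.

\begin{thm}\label{leray}
Let $\Omega\subset\R^2$ be measurable with $0<|\Omega|<\infty$. Let $u\in H^1(\R^2)^2$ and $z\in L^2(\R^2)^2$ vanish a.e. outside $\Omega$, and let $\dv z=0$ in $\R^2$. Then
\begin{equation}\label{lerayineq}
\|\nabla u\|^2\ge\frac{\pi j_1^2}{|\Omega|}\big(\|u\|^2-\|u-z\|^2\big).
\end{equation}
If equality holds and $u\ne0$, then $\Omega$ is a disk up to a null set.
\end{thm}

{\bf Proof.} By scaling, let $|\Omega|=\pi$. Write $u=\beta^\perp$ and $z=\nabla^\perp w$ with $w\in\W(\Omega)$.

\emph{Step 1: three homogeneous maps.} By Lemma~\ref{pos}, the vectors $(R,R')$ and $(W,W')$ are linearly independent for $0<r<1$. Thus $W/R$ has no critical point. In view of its limits at the endpoints, it is a diffeomorphism of $]0,1[$ onto $]0,\infty[$.

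Regard for the moment $(w,\beta)$ as a point of $\R\times\R^2$. If $w>0$ and $\beta\ne0$, there are unique $\alpha>0$ and $r\in\,]0,1[$ such that
$$w=\alpha W(r),\qquad|\beta|=\alpha R(r).$$
With $e=\beta/|\beta|$, we define
$$F=\alpha V(r),\qquad\mathbf H=\alpha^2H(r)\,e,\qquad\mathbf G=\frac{G(r)}{R(r)^2}\,\beta .$$
These maps are positively homogeneous of degrees $1$, $2$ and $1$.

They extend smoothly to $\{w\ge0\}\setminus\{(0,0)\}$. Indeed, $W/R$ has a simple zero at $r=1$, and $V/R$, $H/R^2$, $G/R^2$ are smooth there with values $1,0,0$. Near $r=0$, $(R/W)^2$ is a smooth function of $r^2$ with a simple zero, so $r^2$ is a smooth function of $|\beta|^2/w^2$. There $F=wV/W$ and $\mathbf H=w\beta H/(RW)$, and $V/W$, $H/(RW)$, $G/R^2$ are smooth functions of $r^2$.

We extend the maps to $w<0$ so that $F$ and $\mathbf H$ are even and $\mathbf G$ is odd under $(w,\beta)\mapsto(-w,-\beta)$. They are continuous, with
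\begin{equation}\label{edge}
\begin{array}{ll}
F=|\beta|,\quad \mathbf H=\mathbf G=0,&\text{if }w=0,\\[2pt]
F=c|w|,\quad \mathbf H=\mathbf G=0,&\text{if }\beta=0 .
\end{array}
\end{equation}
Here $c=V(0)/W(0)\le j_1$, because $\mathcal B_r(1,0)>0$. By homogeneity, $F$ and $\mathbf G$ are Lipschitz continuous and $|\nabla\mathbf H|\le C(|w|+|\beta|)$.

We now compose these maps with the functions $(w,\beta)$. Then $\mathbf G\in H^1(\R^2)^2$, $\mathbf H\in W^{1,1}(\R^2)^2$, and $v=F(w,\beta)$ belongs to $\W(\Omega)$ by (\ref{edge}). The function
$$\mathcal N=\dv\mathbf H+\nabla\mathbf G_1\times\nabla\beta_2-\nabla\mathbf G_2\times\nabla\beta_1$$
is the sum of a divergence and two Jacobians, so $\int_{\R^2}\mathcal N\,dx=0$.

\emph{Step 2: a pointwise inequality.} We claim that, a.e. in $\R^2$,
\begin{equation}\label{point}
|\nabla\beta|^2+j_1^2|\nabla w-\beta|^2-j_1^2|\beta|^2+\mathcal N-|\nabla v|^2+j_0^2v^2\mathbf 1_{\{\beta\ne0\}}\ge0 .
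\end{equation}
The gradient of a Sobolev function vanishes a.e. on its zero set. Hence, by (\ref{edge}), the left-hand side is at least $|\nabla\beta|^2-|\nabla|\beta||^2$ a.e. on $\{w=0\}$, and equals $(j_1^2-c^2)|\nabla w|^2$ a.e. on $\{\beta=0\}$. Both are non-negative.

By symmetry it remains to consider the set $\{w>0,\ \beta\ne0\}$, where the chain rule applies a.e. Let $\rho=|\beta|$ and $e=(\cos\vartheta,\sin\vartheta)$. Then $|\nabla\beta|^2=|\nabla\rho|^2+\rho^2|\nabla\vartheta|^2$ and
$$\mathcal N=\nabla(\alpha^2H)\cdot e+\alpha^2H\,e^\perp\cdot\nabla\vartheta+\nabla(\alpha^2G)\times\nabla\vartheta .$$
We introduce the vectors
$$\xi=\nabla\alpha,\qquad\eta=\alpha(\nabla r+e),\qquad\zeta=\rho\,(\nabla\vartheta+e^\perp/r),$$
which vanish for the radial pair $w=W(|x|)$, $\beta=\nabla w$. Since $W'=-R$, we have
\begin{align*}
\nabla\rho&=R\xi+R'\eta-\alpha R'e,&\nabla w-\beta&=W\xi+W'\eta,\\
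\nabla v&=V\xi+V'\eta-\alpha V'e,&\rho\nabla\vartheta&=\zeta-\alpha Re^\perp/r,
\end{align*}
and
\begin{multline*}
\mathcal N=\alpha^2\Big(\frac{G'-H}r-H'\Big)+\alpha\Big(2H\xi+H'\eta-\frac{2G\xi+G'\eta}r\Big)\cdot e\\
+\alpha\,\frac{H-G'}R\,\zeta\cdot e^\perp+\frac{(2G\xi+G'\eta)\times\zeta}R .
\end{multline*}
We substitute these expressions in (\ref{point}). The coefficients of $\alpha^2$, $\alpha\xi\cdot e$, $\alpha\eta\cdot e$ and $\alpha\zeta\cdot e^\perp$ are, in this order,
\begin{gather*}
R'^2+\frac{R^2}{r^2}-j_1^2R^2-V'^2+j_0^2V^2-H'+\frac{G'-H}r,\qquad 2\Big(VV'-RR'+H-\frac Gr\Big),\\
2V'^2-2R'^2+H'-\frac{G'}r,\qquad\frac{H-G'}R-\frac{2R}r .
\end{gather*}
All four vanish by (\ref{HG}) and (\ref{HGder}). What is left is
$$
|R\xi+R'\eta|^2+j_1^2|W\xi+W'\eta|^2-|V\xi+V'\eta|^2+|\zeta|^2+\frac{(2G\xi+G'\eta)\times\zeta}R .
$$
Its minimum with respect to $\zeta$ is $\mathcal B_r(\xi_1,\eta_1)+\mathcal B_r(\xi_2,\eta_2)\ge0$. This proves (\ref{point}).

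\emph{Step 3: conclusion.} Integrating (\ref{point}), we get
$$\|\nabla u\|^2+j_1^2\|u-z\|^2-j_1^2\|u\|^2\ge\|\nabla v\|^2-j_0^2\int_\Omega v^2dx .$$
Since $v>0$ wherever $u\ne0$, both assertions follow from Lemma~\ref{fk}. \hfill$\Box$\\

The choice $z=u$ gives the Faber-Krahn inequality for the Stokes operator.

\begin{cor}\label{stokes}
Let $\Omega\subset\R^2$ be an open set of finite measure. Then $|\Omega|\,\|\nabla u\|^2\ge\pi j_1^2\|u\|^2$ for all $u\in H^1_0(\Omega)^2$ with $\dv u=0$. Equality holds on the unit disk for the field (\ref{rot}).
\end{cor}

\section{The potential part}

In this section $N=2$. We call a function $\varphi$ on an open set $\Omega$ \emph{admissible} if it is harmonic, $\nabla\varphi\in L^2(\Omega)^2$, and $\nabla\varphi$ has zero flux through every smooth Jordan curve contained in $\Omega$. The idea of reducing a Poincar\'e inequality to such functions, which are real parts of holomorphic functions, goes back to Hamilton~\cite{ham}.

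For $\varphi$ admissible and $\epsilon>0$, we set
\begin{equation}\label{resist}
\Phi(h)=\int_{\{\varphi=h\}}|\nabla\varphi|\,d\mathcal H^1,\qquad
\varrho(h)=\int_0^h\frac{d\tau}{\Phi(\tau)+\epsilon/(1+\tau^2)} .
\end{equation}
By the coarea formula, $\int_\R\Phi\,dh=\int_\Omega|\nabla\varphi|^2dx$. Hence $\varrho$ is a locally Lipschitz increasing bijection of $\R$ with $\varrho'>0$ a.e. Its inverse is therefore locally absolutely continuous, and
\begin{equation}\label{inv}
\int_\R|(\varrho^{-1})'|^2dx=\int_\R\frac{dh}{\varrho'(h)}=\int_\Omega|\nabla\varphi|^2dx+\pi\epsilon .
\end{equation}
Our first lemma is a version of the classical length-area argument of Carleman and Ahlfors.

\begin{lemm}\label{hardy}
Let $\varphi$ be admissible in $\Omega$ and let $\xi=\varrho\circ\varphi$. Then
$$\int_\Omega v^2|\nabla\xi|^2dx\le\frac1{\pi^2}\|\nabla v\|^2\qquad\text{for all }v\in H^1_0(\Omega).$$
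\end{lemm}

{\bf Proof.} By Fatou's Lemma we may take $v\in C_c^\infty(\Omega)$. By Sard's Theorem, a.e. $h$ is a regular value of $\varphi$ with $\Phi(h)<\infty$. No component of $\{\varphi=h\}$ is then a closed curve, since the flux through it would not vanish. So each component is an open arc, relatively closed in $\Omega$, on which $v$ has compact support.

We parametrize the arc by a primitive of $|\nabla\varphi|\,d\mathcal H^1$. The parameter ranges over an interval of length at most $\Phi(h)$. Applying Wirtinger's inequality and summing over the arcs, we get
$$
\int_{\{\varphi=h\}}v^2|\nabla\varphi|\,d\mathcal H^1\le\frac{\Phi(h)^2}{\pi^2}\int_{\{\varphi=h\}}\frac{|\nabla v|^2}{|\nabla\varphi|}\,d\mathcal H^1 .
$$
We multiply by $\varrho'(h)^2$, use $\varrho'\Phi\le1$, and integrate in $h$ by the coarea formula. \hfill$\Box$\\

Next we select a field whose support cannot be profitably reduced, in the spirit of the shape subsolutions of Bucur~\cite{buc}.

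\begin{lemm}\label{select}
Let $\Omega_0\subset\R^2$ be a non-empty open set of finite measure, $a>0$ and $0<\theta<1$. Then the functional
$$\mathcal J(u)=|\{u\ne0\}|^\theta\,Q_a(u)/\|u\|^2$$
has a minimizer $u$ in $H^1_0(\Omega_0)^2\setminus\{0\}$. Normalize it by $\|u\|=1$ and let $\omega=\{u\ne0\}$. It has the following properties.
\begin{itemize}
\item[(i)] $|\omega|\,Q_a(u)\le|\Omega_0|\,\Lambda_a[\Omega_0]$.
\item[(ii)] If $\Omega\subset\Omega_0$ is open, $u\in H^1_0(\Omega)^2$ and $\varphi$ is admissible in $\Omega$, then
$$\inf_{c\in\R}\int_\omega(\varphi-c)^2dx\le\frac{2\sqrt{1+a}}{\sqrt3\,\pi\theta}\,|\omega|\int_\Omega|\nabla\varphi|^2dx .$$
\end{itemize}
\end{lemm}

{\bf Proof.} Lemma~\ref{fk}, rescaled and applied to the components of $u$, gives $\mathcal J(u)\ge(\pi j_0^2)^\theta Q_a(u)^{1-\theta}$ whenever $\|u\|=1$. A normalized minimizing sequence is therefore bounded in $H^1_0(\Omega_0)^2$. A subsequence converges weakly, in $L^2$ and a.e., and its limit is a minimizer by lower semicontinuity and Fatou's Lemma. Statement (i) follows from $\mathcal J(u)\le|\Omega_0|^\theta\Lambda_a[\Omega_0]$ and $|\omega|\le|\Omega_0|$.

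To prove (ii), let $\Lambda=Q_a(u)$, $L=\sqrt{1+a}/\pi$ and $\xi=\varrho\circ\varphi$. Let $\chi=\Theta\circ\xi$, where $\Theta$ is bounded and $1$-Lipschitz. By Lemma~\ref{hardy}, multiplication by $\chi$ maps $H^1_0(\Omega)$ into itself. The field $u$ minimizes the Rayleigh quotient among the fields in $H^1_0(\Omega_0)^2$ vanishing outside $\omega$, so its first variation in the direction $\chi^2u$ is zero. Expanding $Q_a(\chi u)$ and using Lemma~\ref{hardy} again, we obtain
$$
Q_a(\chi u)=\Lambda\|\chi u\|^2+\int_\Omega\big(|u|^2|\nabla\chi|^2+a(u\cdot\nabla\chi)^2\big)dx\le\Lambda\big(\|\chi u\|^2+L^2\big).
$$
Suppose that $\chi$ vanishes on a subset of $\omega$ of measure $S|\omega|$. From $\mathcal J(u)\le\mathcal J(\chi u)$ and $(1-S)^\theta\le1-\theta S$ we deduce that
$$\theta S\le\frac{L^2}{L^2+\|\chi u\|^2},$$
which is also trivially true if $\chi u=0$. We choose $\chi=\min\{(y-\xi)_+,n\}$ with $y\in\R$, and let $n\to\infty$. With $S(y)=|\omega\cap\{\xi\ge y\}|/|\omega|$, this gives
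\begin{equation}\label{tail}
\theta S(y)\le L^2\Big(L^2+\int_\Omega(y-\xi)_+^2|u|^2dx\Big)^{-1}.
\end{equation}
Since $S(y)>0$ for some $y$, we have $\xi_-u\in L^2$. The same argument for $-\xi$ shows that $\xi_+u\in L^2$. So $y_0=\int_\Omega\xi|u|^2dx$ is well defined. Applying Jensen's inequality in (\ref{tail}), we get
$$S(y_0+y)\le\frac{1}{\theta\,(1+y^2/L^2)}\qquad\text{for }y>0 .$$

Let $c=\varrho^{-1}(y_0)$ and $f(y)=\varrho^{-1}(y_0+y)-c$, so that $\varphi-c=f(\xi-y_0)$ and $f(0)=0$. The function $f_0(y)=y(L^2+y^2)^{-1/2}$ is a positive increasing solution of $-f_0''=3L^{-2}(1+y^2/L^2)^{-2}f_0$ on $]0,\infty[$. Expanding $\int(f'-ff_0'/f_0)^2dy\ge0$ and integrating by parts, we find
$$\int_0^\infty\frac{f^2\,dy}{(1+y^2/L^2)^2}\le\frac{L^2}3\int_0^\infty f'^2dy .$$
Therefore, by the Cauchy-Schwarz inequality,
$$
\int_{\omega}(\varphi-c)_+^2dx=2|\omega|\int_0^\infty f(y)f'(y)S(y_0+y)\,dy\le\frac{2L|\omega|}{\sqrt3\,\theta}\int_0^\infty f'^2dy .
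$$
In the same way, $\int_\omega(\varphi-c)_-^2dx$ is bounded by the same constant times $\int_{-\infty}^0f'^2dy$. We add the two estimates, use (\ref{inv}), and let $\epsilon\to0$. \hfill$\Box$\\

We can now prove the isoperimetric inequality.

\begin{thm}\label{large}
If $a\ge300$, then $|\Omega_0|\,\Lambda_a[\Omega_0]\ge\pi j_1^2$ for every non-empty open set $\Omega_0\subset\R^2$ of finite measure.
\end{thm}

{\bf Proof.} By monotonicity we may take $a=300$. Let $\theta=0.99$ and let $u$, $\omega$ be as in Lemma~\ref{select}. We choose $u$ quasi-continuous and equal to zero outside $\Omega_0$. Let $\Omega$ be any open set with $\omega\subset\Omega\subset\Omega_0$. A function in $H^1(\R^2)$ belongs to $H^1_0(\Omega)$ if and only if it vanishes quasi-everywhere outside $\Omega$, see \cite[Thm.~3.3.42]{hp}. Hence $u\in H^1_0(\Omega)^2$.

The spaces $\nabla^\perp\W(\Omega)$ and $\nabla\W(\Omega)$ are closed and mutually orthogonal in $L^2(\Omega)^2$. We can thus write
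$$u=z+\nabla\psi+b,$$
where $z\in\nabla^\perp\W(\Omega)$, $\psi\in\W(\Omega)$, and $b$ is orthogonal to both spaces. Since $\|\nabla\psi\|^2=-\int_\Omega\psi\dv u\,dx$, Lemma~\ref{fk} gives
\begin{equation}\label{psi}
\|\nabla\psi\|^2\le\frac{|\Omega|}{\pi j_0^2}\|\dv u\|^2 .
\end{equation}

The field $b$ is divergence free and curl free in $\Omega$, hence smooth. Given a smooth Jordan curve in $\Omega$, the space $\W(\Omega)$ contains a smooth function which equals $1$ inside the curve and drops to $0$ in a thin collar around it. Testing with this function shows that the flux and the circulation of $b$ on the curve vanish. So $b=\nabla\varphi$ with $\varphi$ admissible.

By Lemma~\ref{select}~(ii) we have $\varphi\in L^2(\omega)$, and $\dv u=0$ a.e. outside $\omega$. Integrating by parts against the truncations of $\varphi-c$ and passing to the limit, we get
$$\|b\|^2=\int_\Omega u\cdot\nabla\varphi\,dx=-\int_\omega(\varphi-c)\dv u\,dx$$
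for every $c\in\R$. Using Lemma~\ref{select}~(ii) once more, we obtain
\begin{equation}\label{bb}
\|b\|^2\le\frac{2\sqrt{1+a}}{\sqrt3\,\pi\theta}\,|\Omega|\,\|\dv u\|^2 .
\end{equation}
Since $\|u\|=1$ and $\|u-z\|^2=\|\nabla\psi\|^2+\|b\|^2$, Theorem~\ref{leray} with (\ref{psi}) and (\ref{bb}) yields
$$
\frac{\pi j_1^2}{|\Omega|}\le\|\nabla u\|^2+\Big(\frac{j_1^2}{j_0^2}+\frac{2j_1^2\sqrt{301}}{0.99\sqrt3}\Big)\|\dv u\|^2 .
$$
The number in brackets is less than $2.6+297.2<300$, so $\pi j_1^2\le|\Omega|\,Q_a(u)$. We let $|\Omega|\to|\omega|$ and apply Lemma~\ref{select}~(i). \hfill$\Box$

\section{Minimization under volume constraint}

\subsection{The Lam\'e system}

We first identify the cases in which a small deformation improves on the ball. For $N=2$ the following lemma is contained in \cite{hlp}. Its analogue for the Stokes operator in $\R^3$ is in \cite{hmp}.

\begin{lemm}\label{notball}
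Let $a>0$. If $N\ge3$, or if $N=2$ and $\Lambda_a[B]<j_1^2$, then there are arbitrarily small smooth deformations $\Omega$ of $B$ with $|\Omega|=|B|$ and $\Lambda_a[\Omega]<\Lambda_a[B]$.
\end{lemm}

{\bf Proof.} Let $\Lambda=\Lambda_a[B]$ and let $u$ be a corresponding eigenvector, which is smooth on $\overline B$. On $\partial B$, with outer normal $n$, set
$$\mathcal E(u)=|\partial_nu|^2+a(\partial_nu\cdot n)^2 .$$
Let $\phi_\epsilon=I+\epsilon\psi$ with $\psi$ a smooth vector field. As in Hadamard's formula, cf. \cite{bl,hlp}, the Rayleigh quotient of $u\circ\phi_\epsilon^{-1}$ on $\phi_\epsilon(B)$ has derivative
$$-\|u\|^{-2}\int_{\partial B}\mathcal E(u)\,\psi\cdot n\,d\sigma$$
at $\epsilon=0$. Indeed, in the derivative of $Q_a-\Lambda\|\cdot\|^2$, the motion of the boundary contributes $\int_{\partial B}\mathcal E(u)\psi\cdot n\,d\sigma$. After an integration by parts, the variation $-(\psi\cdot\nabla)u$ of the field contributes $-2$ times the same integral.

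If $\mathcal E(u)$ is not constant, we can make this derivative negative with $\int_{\partial B}\psi\cdot n\,d\sigma=0$. The volume then changes by $O(\epsilon^2)$, and a dilation restores it. So it suffices to find an eigenvector for which $\mathcal E(u)$ is not constant. By (\ref{upper}) there are two cases.

If $\Lambda=j_{N/2}^2$, then $N\ge3$ and $u_*$ is an eigenvector. The function $\mathcal E(u_*)$ is a positive multiple of $x_1^2+x_2^2$, so it is not constant.

Suppose now that $\Lambda<j_{N/2}^2$, and let $v_1$ be the first Dirichlet eigenfunction of the Laplacian on $B$. A field with $\int_Bv_1u\,dx=0$ satisfies $\|\nabla u\|^2\ge j_{N/2}^2\|u\|^2$. Hence $u\mapsto\int_Bv_1u\,dx$ is injective on the eigenspace. This map commutes with the action of the orthogonal group, so it is onto $\R^N$. Its inverse has the form $e\mapsto M(\cdot)e$, where $M(Ox)=OM(x)O^T$ for all orthogonal $O$. Consequently $M(x)$ is a combination of $I$ and $x\otimes x$ with radial coefficients. For a unit vector $e$ and $u=Me$, it follows that
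$$\dv u=f_1(|x|)\,e\cdot x,\qquad\omega_{ij}:=\partial_iu_j-\partial_ju_i=f_2(|x|)(x_ie_j-x_je_i).$$
The Lam\'e system can be written as
\begin{equation}\label{hodge}
\Lambda u_j=-(1+a)\partial_j\dv u-\sum_i\partial_i\omega_{ij}.
\end{equation}
Moreover, $\dv u$ and $\omega_{ij}$ solve the Helmholtz equation with parameters $\ell_1^2=\Lambda/(1+a)$ and $\ell_2^2=\Lambda$ respectively. So $f_i$ is a multiple of $r^{-N/2}J_{N/2}(\ell_ir)$. The product formula for $J_{N/2}$, with positive zeros $j_{N/2,m}$, gives
$$f_i'(1)=-y_if_i(1),\qquad y_i=\sum_{m\ge1}\frac{2\ell_i^2}{j_{N/2,m}^2-\ell_i^2}.$$
Since $\ell_1<\ell_2<j_{N/2}$, we have $y_2>(1+a)y_1>0$. The numbers $f_1(1)$ and $f_2(1)$ are not both zero, for otherwise $f_1=f_2=0$ and $u=0$ by (\ref{hodge}).

On $\partial B$, equation (\ref{hodge}) becomes
$$
0=\big[(1+a)f_1(1)+(N-1-y_2)f_2(1)\big]e+\big[y_2f_2(1)-(1+a)y_1f_1(1)\big](e\cdot x)x .
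$$
Both brackets must vanish, and the second one gives $|f_1(1)|>|f_2(1)|$. Finally, $|\partial_nu|^2=(\dv u)^2+\sum_{i<j}\omega_{ij}^2$ and $\partial_nu\cdot n=\dv u$ on $\partial B$. Therefore
$$\mathcal E(u)=(1+a)f_1(1)^2(e\cdot x)^2+f_2(1)^2\big(1-(e\cdot x)^2\big),$$
which is not constant. \hfill$\Box$

\begin{thm}\label{main}
There is a constant $a_*$, with
$$5.44<(j_1/j_0)^4-1\le a_*\le300,$$
for which the following holds for all $N\ge2$ and $a>0$.
\begin{itemize}
\item[(i)] If $N=2$ and $a\ge a_*$, then $|\Omega|\,\Lambda_a[\Omega]\ge\pi j_1^2=|B|\,\Lambda_a[B]$ for every non-empty open set $\Omega$ of finite measure.
\item[(ii)] If $N=2$ and $a>a_*$, equality holds in (i) if and only if $\Omega$ is a disk from which a set of zero capacity has been removed.
\item[(iii)] If $N\ge3$, or if $N=2$ and $a<a_*$, there is a bounded open set $\Omega$ with $|\Omega|=|B|$ and $\Lambda_a[\Omega]<\Lambda_a[B]$.
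\end{itemize}
\end{thm}

{\bf Proof.} Let $\mathcal S$ be the set of those $a>0$ such that $|\Omega|\,Q_a(u)\ge\pi j_1^2\|u\|^2$ for all planar open sets $\Omega$ of finite measure and all $u\in H^1_0(\Omega)^2$. This set is closed in $]0,\infty[$ and stable under increasing $a$. It contains $300$ by Theorem~\ref{large}.

Let $m=(1+a)^{1/4}$, let $v_1(x)=J_0(j_0|x|)$, and consider the field $u=(v_1(x_1/m,mx_2),0)$ on the ellipse with semi-axes $m$ and $1/m$. The ellipse has area $\pi$, and
$$Q_a(u)=(1+a)\|\partial_1u_1\|^2+\|\partial_2u_1\|^2=\sqrt{1+a}\,j_0^2\|u\|^2 .$$
Hence $\sqrt{1+a}\,j_0^2\ge j_1^2$ for $a\in\mathcal S$. So $\mathcal S=[a_*,\infty[$ with $a_*$ in the stated range, and (i) follows from (\ref{upper}).

Let $a>a_*$, $|\Omega|=\pi$ and $\Lambda_a[\Omega]=j_1^2$, and let $u$ be a first eigenvector. Since $Q_{a_*}(u)\ge j_1^2\|u\|^2=Q_a(u)$, we have $\dv u=0$. Thus equality holds in Theorem~\ref{leray} with $z=u$. After a translation, $\Omega$ coincides with $B$ up to a null set, and $\Omega\subset B$ because $\Omega$ is open.

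Then $u$ is also a first eigenvector on $B$, so $-\Delta u=j_1^2u$ there. Hence $u=|x|^{-1}J_1(j_1|x|)Mx$ for a constant matrix $M\ne0$, and $\dv u=0$ forces $M$ to be antisymmetric. So $u$ vanishes in $B$ only at the origin. As $u$ vanishes quasi-everywhere on $B\setminus\Omega$, this set has zero capacity. Conversely, removing such a set does not change $H^1_0(B)$. This proves (ii).

Statement (iii) follows from Lemma~\ref{notball}, unless $N=2$ and $\Lambda_a[B]=j_1^2$. In that case, since $a\notin\mathcal S$, some open set satisfies $|\Omega|\,\Lambda_a[\Omega]<\pi j_1^2$. By density of $C_c^\infty(\Omega)$ we may take it bounded, and by scaling we may take $|\Omega|=\pi$. \hfill$\Box$\\

In terms of the Poisson ratio, the threshold is $\nu_*=(1-1/a_*)/2$, and it lies between $0.408$ and $0.4984$.

\subsection{The Reissner-Mindlin system}

Let $t,\lambda,\mu,k>0$ and $a=(\lambda+\mu)/\mu$. In the notation of \cite{bl}, the first eigenvalue of the clamped Reissner-Mindlin plate of thickness $t$ is
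$$
\gamma_{1,t}[\Omega]=\min\frac{\frac\mu{12}Q_a(\beta)+\frac{\mu k}{t^2}\|\nabla w-\beta\|^2}{\|w\|^2+\frac{t^2}{12}\|\beta\|^2},
$$
where $(\beta,w)$ ranges over the non-zero elements of $H^1_0(\Omega)^N\times H^1_0(\Omega)$. By scaling $\Omega$ and $t$ together, it is enough to consider sets with the measure of the unit ball.

\begin{thm}\label{rm}
Let $k>(j_{N/2}/j_{N/2-1})^2$.
\begin{itemize}
\item[(i)] If $N=2$, $a>a_*$ and
$$t^2>\frac{12k}{kj_0^2-j_1^2}\Big(1+\frac k{a-a_*}\Big),$$
then $\gamma_{1,t}[\Omega]\ge\gamma_{1,t}[B]$ for every open set with $|\Omega|=|B|$. Equality holds only for disks, up to sets of zero capacity.
\item[(ii)] If $N\ge3$, or if $N=2$ and $a<a_*$, there is a bounded open set $\Omega$ with $|\Omega|=|B|$ such that $\gamma_{1,t}[\Omega]<\gamma_{1,t}[B]$ for all sufficiently large $t$.
\end{itemize}
\end{thm}

{\bf Proof.} Set $\kappa=12k/t^2$ and $v=\sqrt\kappa\,w$. Then
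$$
\frac{t^2}\mu\gamma_{1,t}[\Omega]=\min\frac{Q_a(\beta)+\kappa\|\beta\|^2+\|\nabla v\|^2+2\sqrt\kappa\int_\Omega v\dv\beta\,dx}{\|\beta\|^2+\|v\|^2/k}.
$$
Let $0<a'<a$. The mixed term is at least $-(a-a')\|\dv\beta\|^2-\kappa\|v\|^2/(a-a')$. We use the scalar Faber-Krahn inequality for a lower bound, and the choice $v=0$ for an upper bound. For $|\Omega|=|B|$ this gives
\begin{equation}\label{two}
\min\Big\{\Lambda_{a'}[\Omega]+\kappa,\ k\Big(j_{N/2-1}^2-\frac\kappa{a-a'}\Big)\Big\}\le\frac{t^2}\mu\gamma_{1,t}[\Omega]\le\Lambda_a[\Omega]+\kappa .
\end{equation}

In case (i), the assumption on $t$ allows us to choose $a'\in\,]a_*,a[$ such that the second entry of the minimum exceeds $j_1^2+\kappa$. By Theorem~\ref{main}, the left-hand side of (\ref{two}) is then at least $j_1^2+\kappa$, with equality only for disks up to sets of zero capacity. The right-hand side equals $j_1^2+\kappa$ for $\Omega=B$. This proves (i).

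In case (ii), let $\Omega$ be given by Theorem~\ref{main}~(iii). By continuity, we can choose $a'<a$ with $\Lambda_a[\Omega]<\Lambda_{a'}[B]$. By (\ref{upper}), we also have $\Lambda_a[\Omega]<j_{N/2}^2<kj_{N/2-1}^2$. So for small $\kappa$ the upper bound in (\ref{two}) for $\Omega$ is smaller than the lower bound for $B$. \hfill$\Box$

\begin{thebibliography}{99}

\bibitem{afp} L. Ambrosio, N. Fusco and D. Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.

\bibitem{ab} M.S. Ashbaugh and R.D. Benguria, On Rayleigh's conjecture for the clamped plate and its generalization to three dimensions, \emph{Duke Math. J.} 78 (1995), 1--17.

\bibitem{buc} D. Bucur, Minimization of the $k$-th eigenvalue of the Dirichlet Laplacian, \emph{Arch. Ration. Mech. Anal.} 206 (2012), 1073--1083.

\bibitem{bl} D. Buoso and P.D. Lamberti, Shape sensitivity analysis of the eigenvalues of the Reissner-Mindlin system, \emph{SIAM J. Math. Anal.} 47 (2015), 407--426.

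\bibitem{dsz} G. Dai, Y. Sun and Y. Zhang, Proof of the P\'olya-Szeg\H o conjecture up to dimension 47, arXiv:2611.15243.

\bibitem{ham} D.H. Hamilton, On the Poincar\'e inequality, \emph{Complex Variables Theory Appl.} 5 (1986), 265--270.

\bibitem{hlp} A. Henrot, A. Lemenant and Y. Privat, Minimization of the first eigenvalue for the Lam\'e system, arXiv:2412.06437.

\bibitem{hmp} A. Henrot, I. Mazari-Fouquer and Y. Privat, Is the Faber-Krahn inequality true for the Stokes operator?, arXiv:2401.09801.

\bibitem{hp} A. Henrot and M. Pierre, \emph{Shape variation and optimization}, European Mathematical Society, 2018.

\bibitem{nad} N.S. Nadirashvili, Rayleigh's conjecture on the principal frequency of the clamped plate, \emph{Arch. Ration. Mech. Anal.} 129 (1995), 1--10.

\bibitem{sur} D. Suragan, Rayleigh's conjecture in dimensions four and five, arXiv:2611.11250.

\bibitem{tz} Tang and Zhang, Proof of the planar P\'olya-Szeg\H o buckling conjecture, preprint, 2026, as cited in \cite{dsz,sur}.

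\end{thebibliography}

\end{document}
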